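\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cI}{\mathcal I}\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}\newcommand{\cU}{\mathcal U}
\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}\newcommand{\bP}{\mathbf P}
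\newcommand{\bH}{\mathbf H}\newcommand{\bI}{\mathbf I}\newcommand{\ba}{\mathbf a}
\newcommand{\ee}{\mathbf e}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm N}\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\nr}{nr}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title{Stark points and Stark--Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elliptic Stark conjecture of Darmon, Lauder and Rotger expresses a $p$-adic iterated integral, attached to an elliptic curve $E$ and two modular forms of weight one, as a regulator of global points divided by the logarithm of a unit. We consider theta series of a \emph{real} quadratic field $K$, at a prime $p\geq5$ that is inert in $K$ and of multiplicative reduction for $E$. We prove that the conjectured formula holds with Darmon's Stark--Heegner points in the regulator and the fundamental unit of $K$ in the denominator. In this setting the elliptic Stark conjecture therefore follows from Darmon's conjecture. The proof represents the iterated integral by a $p$-adic mock modular form, and obtains the Stark--Heegner points as limits of ordinary and critical slope homology classes.
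\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve, with newform $f$. Let $g$ and $h$ be newforms of weight one with mutually inverse characters, and let $\varrho=\varrho_g\otimes\varrho_h$ be the product of their Artin representations. Suppose that $L(E,\varrho,s)$ has a double zero at $s=1$. One then expects two independent equivariant maps from $\varrho$ to $E(H)\otimes\bar\Q$, where $H$ is the field cut out by $\varrho$. The \emph{elliptic Stark conjecture} of \cite{DLR} predicts that, for suitable test vectors,
\begin{equation}\label{ES}
\int_{\breve\gamma}\breve f\cdot\breve h\ \overset{?}{=}\ \frac{R_{g_\alpha}(E,\varrho)}{\log_p(u_{g_\alpha})}.
\end{equation}
On the left is a $p$-adic iterated integral, which is a value of a triple product $p$-adic $L$-function. On the right are a $2\times2$ determinant of logarithms of points of $E(H)$, called Stark points, and a Stark unit for the adjoint of $g$. The integrals should vanish when the rank exceeds two.

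Formula \eqref{ES} is proved in \cite{DLR} for theta series of an imaginary quadratic field in which $p$ splits. Casazza and Rotger \cite{CR} computed the algebraic constant in it when $h$ is Eisenstein. Both proofs factor a $p$-adic $L$-function along a Hida family of theta series. A real quadratic field has no such families. For its theta series the evidence in \cite{DLR} is numerical, unless they also come from an imaginary field. The real quadratic case is of special interest because Darmon \cite{Da} has given a second, quite different, conjectural construction of the same points.

To state our result, assume that $E$ has conductor $pM$ with $p\geq5$ and $p\nmid M$. Let $K$ be a real quadratic field of discriminant $D$ in which $p$ is inert, and let $\epsilon$ generate its totally positive units. Let $\psi_g,\psi_h$ be finite order Hecke characters of $K$, of mixed signature and unramified at $p$, whose product is trivial on the id\`eles of $\Q$. Let $g,h$ be their theta series. Writing $\psi'$ for the conjugate of $\psi$ under $\mathrm{Gal}(K/\Q)$, we have
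\[
\varrho=\Ind\psi_1\oplus\Ind\psi_2,\qquad \psi_1=\psi_g\psi_h,\qquad \psi_2=\psi_g'\psi_h .
\]
The $\psi_i$ are ring class characters, one totally even and the other totally odd.

\begin{ass}\label{ass}
The $L$-functions $L(E/K,\psi_1,s)$ and $L(E/K,\psi_2,s)$ have the same local root number at every rational prime, and their global root number is $-1$.
\end{ass}

The first condition is the local sign hypothesis of \cite{DLR}. Both hold under Darmon's Heegner hypothesis, that the primes dividing $M$ split in $K$.

Under Assumption \ref{ass} there are \emph{Stark--Heegner points} $P_{\psi_1},P_{\psi_2}\in E(K_p)\otimes\bar\Q$, well defined up to $\bar\Q^\times$ (see \cite{Da}, \cite{Gr}, \cite{GMM} and \S\ref{SH}). Darmon's conjecture says that $P_\psi$ comes from the $\psi$-eigenspace of $E(H)\otimes\bar\Q$, and is non-zero exactly when $L'(E/K,\psi,1)\neq0$. Write $\bar P$ for the Frobenius conjugate of $P$, and put $P^\pm=P\pm a_p(f)\bar P$. Let $\log_E$ be the formal group logarithm for the differential that pulls back to $f\,dq/q$ under a fixed modular parametrisation $\pi_E$. Set
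\[
\Reg(P_{\psi_1},P_{\psi_2})=\det\begin{pmatrix}\log_EP_{\psi_1}&\log_E\bar P_{\psi_1}\\ \log_EP_{\psi_2}&\log_E\bar P_{\psi_2}\end{pmatrix}.
\]

Next we recall the iterated integral. Let $\A$ be the ring of finite ad\`eles \emph{away from $p$}, and let $\pi_f,\pi_g,\pi_h$ be the representations of $\GL_2(\A)$ over $\bar\Q$ attached to the three forms. Let $g_\alpha^*$ be either $p$-stabilisation of the complex conjugate of $g$. Its generalised eigenspace in the overconvergent forms of weight one is classical (Lemma \ref{rigid}), and we realise $\pi_g$ as the smooth dual of this space. With $d=q\,d/dq$ and $\breve f^{[p]}=\sum_{p\nmid n}a_n(\breve f)q^n$, one defines
\[
\int_{\breve\gamma}\breve f\cdot\breve h:=\breve\gamma\bigl(e_{g^*_\alpha}e_{\ord}(d^{-1}\breve f^{[p]}\cdot\breve h)\bigr),\qquad \breve f\in\pi_f,\quad \breve\gamma\in\pi_g,\quad \breve h\in\pi_h .
\]
This is a $\GL_2(\A)$-invariant trilinear form with values in $\bar\Q_p$.

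The component $P_\psi^+$ is already known to be related to $p$-adic $L$-functions. Bertolini and Darmon \cite{BD} express its logarithm as a derivative along the Hida family of $f$. This leads to its rationality for quadratic $\psi$ (\cite{BD}, \cite{Mok}, \cite{LMH}) and, under a non-vanishing hypothesis, to the fact that it comes from a Selmer class (\cite{DR}, \cite{BSV}). These results say nothing about $P_\psi^-$, while every term of the regulator pairs a $P^+$ with a $P^-$. One is left with three questions:
\begin{itemize}
\item Do the constructions of \cite{Da} and \cite{DLR} agree?
\item Is $P^-_\psi$ visible in a $p$-adic $L$-function?
\item How does $\log_p\epsilon$ enter, when there is no Katz $p$-adic $L$-function to supply it?
\end{itemize}
Our main theorem and its proof answer them.

\begin{theorem}\label{main}
Under Assumption \ref{ass} there is a non-zero invariant trilinear form $\lambda:\pi_f\otimes\pi_g\otimes\pi_h\to\bar\Q$ such that, for all test vectors,
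\[
\int_{\breve\gamma}\breve f\cdot\breve h=\lambda(\breve f,\breve\gamma,\breve h)\cdot\frac{\Reg(P_{\psi_1},P_{\psi_2})}{\log_p\epsilon}.
\]
\end{theorem}

No hypothesis is made on ranks, on $E[p]$, or on ramification away from $p$. By \cite{Pr1} the form $\lambda$ is unique up to a scalar, so its non-vanishing on given test vectors is a local question. We deduce Theorem \ref{main} from an identity whose constant is rational and independent of $K$ (Theorem \ref{exact}).

\begin{corollary}\label{cor}
Assume in addition Darmon's conjecture for $\psi_1$ and $\psi_2$. If $L(E,\varrho,s)$ vanishes at $s=1$ to order greater than two, then all the iterated integrals vanish. If the order is two, then $P_{\psi_1}$ and $P_{\psi_2}$ define independent maps $\varrho\to E(H)\otimes\bar\Q$, and \eqref{ES} holds for these maps and suitable test vectors.
\end{corollary}

We do not prove that Stark--Heegner points are global. Thus \eqref{ES} itself remains conditional, whereas Theorem \ref{main} is unconditional. If $\psi_2$ is one of the quadratic characters for which \cite{BD} shows that $P^+_{\psi_2}=2P_{\psi_2}$ is a non-zero global point, and $\lambda(\breve f,\breve\gamma,\breve h)\ne0$, the theorem becomes a formula for the missing component:
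\[
\log_EP^-_{\psi_1}=\frac{2a_p(f)\log_p\epsilon}{\lambda(\breve f,\breve\gamma,\breve h)\,\log_EP^+_{\psi_2}}\int_{\breve\gamma}\breve f\cdot\breve h .
\]

The proof has three parts. In \S\ref{S2} we represent the functional $\breve\gamma$ by residues against an overconvergent mock modular form, whose coefficients prime to $p$ are sums of terms $\log_p(x/\bar x)/\log_p\epsilon$ with $x\in K$. It is a $p$-adic counterpart of the harmonic Maass form of Charollois and Li \cite{CL}, and we take from them the reduction to unary theta series. In \S\ref{S3} we show that the difference between the ordinary and the critical slope refinements of a closed geodesic tends to $P^-$ as the weight tends to two. In \S\ref{S4} we express the iterated integral in higher weight through this difference and pass to the limit. The idea that two refinements differ by a product of logarithms goes back to Perrin-Riou \cite{PR}. The description of a product of Hecke theta series by intersections of geodesics is used in \cite{DHRV}, and intersections weighted by $p$-adic logarithms appear in \cite{DV}.

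Throughout, we fix an isomorphism $\C\simeq\bar\Q_p$, and $p$-adic coefficients lie in a sufficiently large finite extension of $\Q_p$. We write $\cO=\cO_K\otimes\Z_p$, $\Nm(x)=x\bar x$, $\cL(x)=\log_p(x/\bar x)$ and $\ee(x)=e^{2\pi ix}$.

\section{Indefinite theta series and a $p$-adic mock modular form}\label{S2}

\subsection{Incomplete theta integrals}\label{KM}

We recall some facts from \cite{KM} and \cite{FK}. Let $(\cV,Q)$ be a rational quadratic space of signature $(r,r)$, with $r=1$ or $2$, and with a self-dual lattice at $p$. Let $\varphi$ be a Schwartz function on $\cV\otimes\A$, completed at $p$ by the characteristic function of that lattice. Let $\D$ be the symmetric space of negative $r$-planes and $\D_x$ the locus of planes orthogonal to $x$. The Kudla--Millson form $\varphi^0(x)$ is a closed $r$-form on $\D$, Poincar\'e dual to $\D_x$. It is the pull-back of the Gaussian Thom form of the tautological bundle along the section defined by $x$ (see \cite{Br}).

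For a compact, piecewise analytic $r$-chain $\Delta$, put $E_\Delta(x)=\int_\Delta\varphi^0(x)$ and
\[
\vartheta_\Delta(\tau,\zeta)=\sum_{x\in\cV}\varphi(x)\,E_\Delta\Bigl(\sqrt v\,x+\frac{\mathrm{Im}\,\zeta}{\sqrt v}\Bigr)\,q^{Q(x)}\,\ee((x,\zeta)),\qquad v=\mathrm{Im}\,\tau,\quad \zeta\in\cV\otimes\C.
\]
This transforms like a Jacobi form of weight $r$, with $\SL_2$ acting on $\varphi$ by the Weil representation. For a function $A(\tau,\zeta)$ and a polynomial $P$ on $\cV$, write $A(P)=P(\partial_\zeta/2\pi i)A|_{\zeta=0}$, and abbreviate $A(1)$ to $A$. The heat equation reads $\vartheta_\Delta(QP)=d\,\vartheta_\Delta(P)$. We use three further properties.

\begin{enumerate}
\item[(a)] If $P$ is harmonic of degree $k$, then $\vartheta_\Delta(P)$ is a real-analytic modular form of weight $r+k$ and moderate growth. Define its \emph{$q$-expansion} by letting $v\to\infty$ in the coefficient of each $q^n$. Apart from the constant term, it is
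\[
\theta_\Delta(P)=\sum_{Q(x)>0}\varphi(x)P(x)\,(\Delta\cdot\D_x)\,q^{Q(x)}.
\]
Here $\Delta\cdot\D_x=\lim_vE_\Delta(\sqrt v\,x)$ is the intersection number, with fractional weights on $\partial\Delta$.
\item[(b)] The construction is multiplicative for orthogonal sums and products of chains.
\item[(c)] One has $\partial\vartheta_\Delta/\partial\bar\tau=\Xi_{\partial\Delta}$, where $\Xi_c$ is linear in the $(r-1)$-chain $c$ and equivariant under isometries. For an orthogonal sum of two planes, $\Xi_{\{c\}\times\Delta}=\Xi_c\,\vartheta_\Delta$.
\end{enumerate}
For (c), note that $\partial/\partial\bar\tau$ involves only derivatives of $E_\Delta$. By Cartan's formula these are integrals over $\partial\Delta$ of contractions of the Thom form.

\subsection{A mock modular form of weight one}

Now let $\cV=K$ and $Q=\nu\Nm$, where $\nu$ is a positive rational $p$-unit. A point of $\D$ is a vector $c$ on one branch of the hyperbola $Q=-1$. Let $c_0$ be the one proportional to $\sqrt D$. We have $\vartheta_{[c,c']}=\theta_{[c,c']}+R^-_{c'}-R^-_c$, where
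\[
R^-_c(\tau,\zeta)=\frac12\sum_x\varphi(x)\Bigl\{\mathrm{erf}\Bigl(\sqrt\pi\,\bigl(c,\sqrt v\,x+\tfrac{\mathrm{Im}\,\zeta}{\sqrt v}\bigr)\Bigr)-\mathrm{sgn}(c,x)\Bigr\}q^{Q(x)}\ee((x,\zeta)).
\]
Choose $n\ge1$ such that $\epsilon^n$ fixes $\varphi$, let $\Delta=[c_0,\epsilon^nc_0]$, and put
\begin{equation}\label{gtilde}
h_\varphi=\frac1n\,\theta_\Delta(1),\qquad \tilde g_\varphi=\frac{\theta_\Delta(1_{\cO^\times}\cL)}{2n\log_p\epsilon}.
\end{equation}
The first series is Hecke's cusp form of weight one. The second is only a formal series for now.

\begin{lemma}\label{zw}
There is a function $R(\tau,\zeta)$, holomorphic near $\zeta=0$, such that $\hat R=R+R^-_{c_0}$ transforms like a Jacobi form of weight one and level prime to $p$. The map $P\mapsto R(P)$ extends to a bounded measure on $\cO$, with values in $q$-series with poles of bounded order. The same holds for every translate of $\hat R$ by $\SL_2(\Z_{(p)})$. If $\varphi$ is algebraic, so are the coefficients of $R$ at every cusp.
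\end{lemma}

\begin{proof}
We may assume that $\varphi$ is the characteristic function of $x'+x''\sqrt D+A\Z[\sqrt D]$ with $p\nmid A$. Then $R^-_{c_0}$ is a unary theta series times a sum over $x''+A\Z$. Put $m=2\nu DA^2$ and $y=x''/A-\frac12$. Recall the Lerch sum
\[
\mu(u,w;\tau)=\frac{\ee(u/2)}{\vartheta_{\mathrm{Jac}}(w;\tau)}\sum_{i\in\Z}\frac{(-1)^iq^{i(i+1)/2}\ee(iw)}{1-q^i\ee(u)} .
\]
By \cite[Theorem 1.11]{Zw}, adding an explicit error function series in $u-w$ gives a function $\tilde\mu$ that transforms like a Jacobi form of weight $1/2$, with the multiplier of $\eta^{-3}$. Up to a constant factor and finitely many monomials, our sum over $x''+A\Z$ is the non-holomorphic part of
\[
q^{-my^2/2}\,\ee(-yz)\,\tilde\mu\bigl(z+ym\tau+\tfrac34,\tfrac14;m\tau\bigr),\qquad z=-(A\sqrt D,\zeta).
\]
This defines $\hat R$. At $z=0$ both arguments of $\tilde\mu$ are non-zero torsion points of order prime to $p$, and this remains true after a translation by $\SL_2(\Z_{(p)})$. Expand in $q$, using the product formula for $\vartheta_{\mathrm{Jac}}$. The only denominators left are $1-\omega$ and $1-\omega\,\ee((x,\zeta))$, with $x\in K\cap\cO$ and $\omega\neq1$ a root of unity of order prime to $p$. These are units in the algebra of integral measures on $\cO$.
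\end{proof}

\begin{proposition}\label{katz}
The series $\tilde g_\varphi-R^{[p]}$ is a Katz $p$-adic modular form of weight one, meromorphic at the cusps. Its formation from $\hat R$ commutes with $\SL_2(\Z_{(p)})$.
\end{proposition}

\begin{proof}
For a function $P$ on $\cO$ put $P^*(x)=P(\epsilon^nx)-P(x)$. If $P$ is a polynomial, then
\[
\Psi(P):=\theta_\Delta(P)-R(P^*)=\vartheta_\Delta(P)-\hat R(P^*)
\]
is a Taylor coefficient of a Jacobi form that is holomorphic near $\zeta=0$. For homogeneous $P$ it is therefore quasi-modular, and hence a Katz form, of weight $1+\deg P$. By Lemma \ref{zw} and the $q$-expansion principle, $\Psi$ extends to all continuous $P$, and it sends $\Z_p^\times$-invariant functions to forms of weight one. Taking $P=1_{\cO^\times}\cL/(2n\log_p\epsilon)$ shows that $\tilde g_\varphi-R(1_{\cO^\times})$ is such a form.

The heat operator kills $R^-_{c_0}$ and takes Jacobi forms of weight one to Jacobi forms of weight three. Hence $R(Q^i)-d^iR$ is quasi-modular of weight $2i+1$. Let $i=(p-1)p^t$ and $t\to\infty$. We find that $R(1_{\cO^\times})-R^{[p]}$ is also a Katz form of weight one. Each step commutes with $\SL_2(\Z_{(p)})$.
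\end{proof}

\subsection{Overconvergence and the weight one functional}\label{oc}

Let $N$ be a sufficiently divisible multiple of $M$, prime to $p$. Let $X$ and $X_0$ be the modular curves for $\Gamma(N)$ and $\Gamma(N)\cap\Gamma_0(p)$. The two maximal compact subgroups of $\SL_2(\Q_p)$ containing $\Gamma_0(p)$ give maps $\varpi:X_0\to X$ and $\varpi':X_0\to X'$. The curve $X_0$ is the union of two wide opens $W\ni\infty$ and $W'$, which meet in the supersingular annuli. The maps $\varpi$ and $\varpi'$ identify their ordinary parts with the ordinary loci of $X$ and $X'$.

Define $\bU=\varpi'^*\varpi'_*-1$ from forms on $W$ to forms on $W'$, and $\bU=\varpi^*\varpi_*-1$ in the other direction. Near the ordinary loci, $\bU$ is the trace along the lift of Frobenius. Let $\bV$ be the pull-back along that lift. Then $\bU\bV=p$ and $\phi^{[p]}=\phi-p^{-1}\bV\bU\phi$. For tame level $\Gamma_0(M)$ and even weight $w$ we identify $W'$ with $W$ by the Atkin--Lehner involution, so that $\bU=p^{1-w/2}U_p$ and $\bV\phi=p^{w/2}\phi(q^p)$.

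Write $\res$ for the sum of the residues along the supersingular annuli, oriented from $W$. All sums of residues are divided by the degree of $X\to X_0(M)$. The orientation from $W'$ gives $-\res$, and for these two pairings $\bU$ and $\bV$ are adjoint.

Let $S_K$ be the span of the weight one theta series of $K$ on $X$ and on $X'$, pulled back to $X_0$. Let $\mathbb T$ be the good Hecke algebra of Katz forms of weight one and tame level $N$. Let $\mathfrak a\subset\mathbb T$ be the ideal generated by the $T_\ell$ with $\ell$ inert in $K$.

\begin{lemma}\label{rigid}
The ring $(\mathbb T/\mathfrak a)[1/p]$ is a finite product of fields, corresponding to theta series of finite order characters of $K$. An overconvergent form of weight one that is killed by powers of $\mathfrak a$ and of $\bU^2+p$ lies in $S_K$.
\end{lemma}

\begin{proof}
By Chebotarev, the pseudo-character with values in $\mathbb T/\mathfrak a$ vanishes outside $G_K$. It is odd, so over an Artinian local quotient of $(\mathbb T/\mathfrak a)[1/p]$ it is induced from a character $\psi$ of mixed signature. Its determinant has finite order, and the only $\Z_p$-extension of $K$ is cyclotomic. Hence $\psi$ has finite order. As $\mathbb T$ is Noetherian and generated by traces, the first claim follows.

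If $\Ind\psi$ is ordinary of weight one, it is unramified at $p$, with distinct Frobenius eigenvalues $\pm\alpha_\psi$. It is induced from no other real quadratic field. By \cite[Theorem 1.1]{BeDi} the eigencurve is then \'etale over weight space at both stabilisations. So the generalised eigenspaces are classical; see also \cite[\S1]{DLR}.
\end{proof}

Let $e_K$ be the resulting Hecke projector onto $S_K$. It factors through $e_{\ord}$, and so is defined and continuous on Katz forms. For a classical cusp form $\phi$ of weight one on $X_0$, put
\[
\eta_\varphi(\phi)=\sum_{\text{cusps}}\mathrm{Res}\Bigl(\phi\,R\,\frac{dq}q\Bigr),\qquad\text{and set}\qquad \gamma_\varphi=\eta_\varphi\circ e_K .
\]
The functional $\eta_\varphi$ is algebraic when $\varphi$ is. By Stokes' theorem it is a constant times the integral of $\phi\,\Xi_{c_0}$, and by (c) we may replace $c_0$ by any $c\in\D$. The average of $\Xi_c$ over $c\in\Delta$ is Hecke's theta integral (cf.\ \cite{CL}). Therefore $\eta_\varphi$ is a non-zero constant times the Petersson product with Hecke's series for $(K,-Q)$ and the complex conjugate of $\varphi$.

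If $\ell$ is an inert prime with $\ell\nmid N$, including $\ell=p$, the local Weil representation has no vector fixed by the second maximal compact subgroup. Indeed, such a vector would be supported on $\ell\cO_{K,\ell}$ and invariant under translation by $\cO_{K,\ell}$. Consequently $\varpi'_*$ and the inert $T_\ell$ kill $h_\varphi$ and every $\vartheta_{[c,c']}$, and they send $\hat R$ to weakly holomorphic forms.

A \emph{form of type $\varphi$} on an open subset of $X_0$ is a sum $\hat R+\sigma$, where $\sigma$ is a rigid analytic form of weight one whose only poles cancel those of $R$ at the cusps. Its $q$-expansion is $R+\sigma$. If $s$ is of type $\varphi$ on $W$, then $-\bU s$ is of type $\varphi$ on $W'$, while $(\bU^2+p)s$ and the inert $T_\ell s$ are overconvergent forms in the usual sense.

\begin{proposition}\label{mock}
There is a form $s=s_\varphi$ of type $\varphi$ on $W$ with the following properties, where $s'=-\bU s$.
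\begin{enumerate}
\item[(i)] The forms $(\bU^2+p)s$ and $T_\ell s$, for $\ell\nmid Np$ inert, lie in $S_K$.
\item[(ii)] For every overconvergent cusp form $\phi$ of weight one, $\res(\phi\cdot(s'-s))=\gamma_\varphi(\phi)$.
\item[(iii)] The $q$-expansion of $s$ satisfies $s^{[p]}=\tilde g_\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Start with any $s$ of type $\varphi$ on an affinoid strict neighbourhood of the ordinary locus. Since $\bU^2$ is compact, we can modify $s$ so that $\mathfrak e=(\bU^2+p)s$ lies in the finite-dimensional generalised kernel of $\bU^2+p$. The inert $T_\ell s$ then lie there too. By Lemma \ref{rigid} this kernel is $S_K\oplus S'$, and on $S'$ there is a relation $1=\sum A_iT_{\ell_i}$ with $A_i\in\mathbb T[1/p]$ and $\ell_i$ inert. Subtracting from $s$ the $S'$-component of $\sum A_iT_{\ell_i}s$ gives (i). The equation $ps=\mathfrak e-\bU^2s$ continues $s$ analytically to $W$. Note that (i) determines $s$ modulo $S_K$.

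(ii) On the annuli put $\delta=s'-s$. There $-\delta=\varpi'^*\varpi'_*s$ is a pull-back from $X'$, and
\[
\varpi^*\varpi_*s'=\delta+\bigl((p+1)s-\mathfrak e\bigr)=-p\delta+\bigl((p+1)s'-\mathfrak e\bigr)
\]
is a pull-back from $X$. Hence $\bV^2\delta\equiv-p\delta$ modulo overconvergent forms. So the functional $\phi\mapsto\res(\phi\delta)$ is killed by $\bU^2+p$. It is also killed by the inert $T_\ell$, because $T_\ell\delta$ is classical. It therefore factors through $e_K$. On classical forms it equals $\eta_\varphi$, by the residue theorem on $W$ and on $W'$.

(iii) By Proposition \ref{katz}, $\xi=s^{[p]}-\tilde g_\varphi$ is a $p$-depleted Katz form with no poles at any cusp. Let $\mathcal X$ be the space of such forms of all tame levels, modulo $S_K^{[p]}$. The map $\varphi\mapsto[\xi]\in\mathcal X$ is well defined and $\SL_2(\A)$-equivariant, and we must show that it vanishes. Fix a finite set $S\not\ni p$ containing the primes that divide $2\nu DM$ and those where $\varphi$ is not standard.

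Suppose first that $\varphi$ is supported where $Q$ lies in a small compact open subset of $\prod_{\ell\in S}\Q_\ell^\times$. Averaging over translations of $\tau$, we may assume that the exponents of $\xi$ lie in that subset too. After rescaling $\tau$ and $\nu$, they are integers $m$ prime to $S$ that are represented by $Q$ at all primes of $S$. The product formula gives $\chi_K(m)=1$. For inert $\ell$, the form $T_\ell\xi$ lies in $S_K^{[p]}$ and has only exponents with $\chi_K(m)=-1$, so it is zero. By Lemma \ref{rigid} and the duality between forms and Hecke operators, $\xi$ is a combination of theta series $\theta_\psi$, depleted at $S$ and $p$.

It remains, in this case, to exclude characters $\psi$ ramified at $p$. Let $\ell=\kappa\bar\kappa$ be prime, with $\kappa$ totally positive and close to $1$ at $S$. Put $\Delta'=[c_0,\kappa^{-1}c_0]+[c_0,\bar\kappa^{-1}c_0]$. The operator $T_\ell$ replaces the summation variable $x$ by $\kappa x$ and by $\bar\kappa x$, and $\cL(\kappa)+\cL(\bar\kappa)=0$. Hence
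\[
(T_\ell-2)R^-_{c_0}=\vartheta_{\Delta'}-\theta_{\Delta'},\qquad (T_\ell-2)\tilde g_\varphi=\theta_{\Delta'}^{[p]}.
\]
By the first identity $(T_\ell-2)s-\vartheta_{\Delta'}$ is overconvergent, and by Lemma \ref{rigid} it lies in $S_K$. By the second, $(T_\ell-2)\xi\in S_K^{[p]}$. A ramified $\psi$ occurring in $\xi$ would thus satisfy $\psi((\kappa))=1$ for all such $\kappa$, which is absurd. So $[\xi]=0$.

In general, let $C_c^\infty(\Q_\ell^\times)$ act through the unipotent subgroup, by truncating $q$-expansions. We have shown that $\bigotimes_{\ell\in S}C_c^\infty(\Q_\ell^\times)$ kills the image in $\mathcal X$ of the functions that are standard outside $S$. A smooth $\SL_2(\Q_\ell)$-module killed by $C_c^\infty(\Q_\ell^\times)$ is trivial. Removing one prime at a time, we only need to see that $\mathcal X$ has no $\SL_2(\Q_\ell)$-fixed vector. The local components of $S_K$ have unitary cuspidal support, so the Bernstein centre separates them from the trivial representation. A fixed class therefore lifts to a fixed form. Its $q$-expansion is constant and $p$-depleted, hence zero.
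\end{proof}

\section{Classical and $p$-adic homology of Shimura curves}\label{S3}

\subsection{Stark--Heegner points}\label{SH}

By Assumption \ref{ass} and the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ}, there is an indefinite quaternion algebra $B\supset K$, split at $p$, with the following property. The representation $\pi_f$ transfers to a representation $\pi_B$ of $B_\A^\times$, and for $i=1,2$ the $\psi_i$-equivariant functionals on $\pi_B$ form a line.

Identify $B_p$ with $\mathrm{End}_{\Q_p}(K_p)$, and put $\cG=B_p^\times/\Q_p^\times$ and $\PP=K_p^\times/\Q_p^\times$. Fix a compact open $\cU\subset B_\A^\times$. For a $\cG$-module $\Pi$ set
\[
H_i(\Pi)=H_i\bigl(B_+^\times/\Q^\times,\ \Z[B_\A^\times/\A^\times\cU]\otimes\Pi\bigr).
\]
For a compactly induced module this is the homology of a Shimura curve with coefficients. A subscript $f$ denotes localisation at the good Hecke eigenvalues of $f$, or of the form $f_k$ below in weight $k$. A vector $\phi\in\Pi$ fixed by $K_p^\times$ defines a class
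\[
C(\phi)=\tfrac1n\,\epsilon^n\otimes[1]\otimes\phi\in H_1(\Pi)\qquad(\epsilon^n\in\cU),
\]
supported on a closed geodesic.

Let $\Lambda$ be the ring of analytic functions on a small disc around $k=0$. Let $a_p(k)\in\Lambda$ be the $U_p$-eigenvalue of the Hida family of $f$ in weight $k+2$. Define $\omega:\Q_p^\times\to\Lambda^\times$ by $\omega(p)=a_p(k)$ and $\omega(a)=\langle a\rangle^{k/2}$ on units. The formula of Greenberg and Stevens \cite{GS} says that
\[
\omega=\omega_0\cdot\bigl(1+\tfrac k2\log_T+O(k^2)\bigr),
\]
where $\log_T$ is the branch of the logarithm that kills the Tate period $q_E$. Under Tate's uniformisation, $\log_E=\Omega\log_T$ for some $\Omega\in K_p^\times$.

Let $\bI$ be the module of continuous $\phi:K_p^\times\to\Lambda$ with $\phi(az)=\omega(a)^2\phi(z)$, where $g\phi(z)=\omega(\det g)\phi(g^{-1}z)$. Denote its fibres by $I_k$. By Hida theory, after shrinking the disc, the part $\bH$ of $H_1(\bI)$ that belongs to the family of $f$ is a free direct summand, with fibres $\bH_k=H_1(I_k)_f$. This gives a meaning to limits of elements of $\bH_k$. The fibre $\bH_0$ is the $f$-part of the homology of the Shimura curve with Iwahori level at $p$.

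Let $\St$ and $\Sigma$ be the quotients by the constants of $I_0$ and of the span of $I_0$ and $\log_Tz$. The last assertion of the next lemma is the formula of Bertolini and Darmon \cite{BD}.

\begin{lemma}\label{plus}
We have $\bH_0=H_1(\St)_f=H_1(\Sigma)_f$. Put $\bP=C(\log_Tz)$ and $\bar\bP=C(\log_T\bar z)$ in this space. Then $k^{-1}C(\omega\circ\Nm)\to\frac12(\bP+\bar\bP)$ as $k\to0$.
\end{lemma}

\begin{proof}
As $f$ is cuspidal and new at $p$, the constants have no $f$-part in degrees $0$ and $1$. This gives the first equality. Let $\bI'\subset\bI$ consist of the families that are constant at $k=0$. Since $\bH$ is torsion free, the connecting map from $H_2(\bI'/k\bI)_f$ to $H_1(k\bI)_f$ is zero, and $H_1(\bI')_f=k\bH_f$. The derivative at $k=0$ is an equivariant map $\bI'\to\Sigma$, which exhibits $\Sigma$ as the push-out of $\bI'$ along $k\bI\to\St$. This gives the second equality. The derivative of $\omega\circ\Nm$ is $\frac12\log_T(z\bar z)$, which gives the limit.
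\end{proof}

The values of $\bP$ on rational cohomology classes are the $\log_T$ of the Stark--Heegner points of \cite{Da}, \cite{Gr} and \cite{GMM}. As $\cU$ shrinks, $\bP$ becomes a functional on two copies of $\pi_B$, one for each sign at infinity. Let $\bP_\psi$ be the average of $\psi^{-1}(t)\,t\bP$ over $K_\A^\times/K_+^\times\A^\times$, where $K^\times_+$ is the group of elements of positive norm. It is supported on the sign determined by $\psi$. By multiplicity one, for $\psi=\psi_1,\psi_2$,
\begin{equation}\label{defP}
\Omega\,\bP_\psi=\log_E(P_\psi)\,\ell_\psi,\qquad \Omega\,\bar\bP_\psi=a_p(f)\log_E(\bar P_\psi)\,\ell_\psi,
\end{equation}
where $\ell_\psi$ is a non-zero equivariant functional defined over $\bar\Q$. This is the point $P_\psi$ of the introduction.

\subsection{The two refinements}

From now on $j=(p-1)p^t$ with $t$ large, $k=2j$, and limits are taken as $t\to\infty$. Let $f_k\in S_{k+2}(\Gamma_0(M))$ be the newform in the family, and put
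\[
\alpha=p^{-j}a_p(k),\qquad\beta=p/\alpha,\qquad a=\alpha+\beta .
\]

The balls $e\subset\PP$ are the oriented edges of the Bruhat--Tits tree, with origin $o(e)$ and terminus $t(e)$. The \emph{residue discs} are the $p+1$ balls whose origin is the lattice $\cO$. For even $\kappa$, let $\cA_\kappa$ be the $\cG$-module of finite sums of symbols $[e,\phi]$, where $\phi$ is analytic and homogeneous of degree $\kappa$ on the cone over $e$. The action is twisted by $\det^{\kappa/2}$. Let $\bU[e,\phi]$ be the sum of the restrictions of $\phi$ to the $p$ maximal proper sub-balls of $e$. Then $p^{\kappa/2}\bU$ is the usual compact operator on overconvergent homology, and we use its slope decompositions as in \cite{Ha}.

Let $\cP_k\subset\cA_k$ be spanned by the elements $[v,P]=\sum_{o(e)=v}[e,P]$, with $v$ a vertex and $P$ a polynomial. It computes classical homology.

\begin{lemma}\label{nocomp}
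Let $\rho\in\{\alpha,\beta\}$. The eigensystem $(f_k,\bU=\rho)$ does not occur in $H_*(\cA_\kappa)$ if $\kappa\neq k$. This holds also for $k=0$. For $k>0$, the space $H_*(\cP_k)_f$ is concentrated in degree one and maps isomorphically to the generalised $(f_k,\rho)$-eigenspace of $H_*(\cA_k)$.
\end{lemma}

\begin{proof}
In the self-dual normalisation, the Galois representation of a finite slope class of weight $\kappa$ has Sen weights $-\kappa/2$ and $\kappa/2+1$. So only $\kappa=-k-2$ needs attention. There $\alpha$ has negative slope and $\beta$ is ordinary. An ordinary class would split the local Galois representation of $f_k$ at $p$. That representation is non-split for a Tate curve, and hence for $k$ near $0$.

Modulo piecewise polynomials, $\cA_k$ has the same finite slope homology as $\cA_{-k-2}$. So the last claim reduces to the classical one about $p$-stabilisation, which holds since $\alpha\ne\beta$ and $\rho^2\neq1$.
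\end{proof}

The quotient $J_\rho=\cA_k/(\bU-\rho)$ is a locally analytic principal series, and $H_1(J_\rho)_f=H_1(\cP_k)_f$. Write $[e,\phi]_\rho$ for the image of a symbol. We embed $J_\alpha$ in $I_k$ by sending $[e,\phi]_\alpha$, for a residue disc $e$, to the function $1_e\phi$ on $\cO^\times$. This identifies $H_1(\cP_k)_f$ with $\bH_k$.

The module $\cP_k$ has the same image $\pi_k$ in $J_\alpha$ and in $J_\beta$, namely the locally polynomial vectors. In it, $(\rho^2-1)[e,P]_\rho=\rho[t(e),P]-[o(e),P]$. Eliminating $[t(e),P]$ gives, for a residue disc $e$,
\begin{equation}\label{inter}
[e,P]_\beta-(1-pb)[e,P]_\alpha=b\,1_{\PP\setminus e}P,\qquad b=\frac{1-\beta/\alpha}{1-\beta^2}=1+O(p^k).
\end{equation}

Let $\mathcal E_k$ be the sum of $I_k$ and $J_\beta$ amalgamated over $\pi_k$; such amalgams are familiar from \cite{BE}. Since $J_\beta/\pi_k=\cA_{-k-2}/(\bU-\beta)$, Lemma \ref{nocomp} gives $H_1(\mathcal E_k)_f=\bH_k$. The group $K_p^\times$ fixes $\Nm^j\cL$ up to multiples of the polynomial $\Nm^j$. It therefore fixes
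\[
w_k=\binom kj\sum_{e}\bigl([e,\Nm^j\cL]_\beta-[e,\Nm^j\cL]_\alpha\bigr)\in\mathcal E_k,
\]
where $e$ runs over the residue discs.

\subsection{A limit formula in critical slope}

The critical slope classes do not vary in a family, since their slopes tend to infinity. Nevertheless we have the following.

\begin{proposition}\label{minus}
The classes $C(w_k)\in\bH_k$ tend to $-(p+1)(\bP-\bar\bP)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a notion of limit.} Let $\wedge$ be a unimodular alternating form on $\cO$. For $\xi$ of degree $-k-2$, write $\int_x^y\xi$ for the function $z\mapsto\int_x^y(z\wedge w)^k\xi(w)\,w\wedge dw$. In an affine coordinate it is $\int_x^y(z-t)^k\xi(t)\,dt$. For $x\in e$ put
\[
\sigma[e,\xi,x]=\Bigl[e,\int_x^z\xi\Bigr]_\beta-(1-pb)\Bigl[e,\int_x^z\xi\Bigr]_\alpha\in\mathcal E_k .
\]
This depends equivariantly on $(e,\xi,x)$, and it lifts $[e,\xi]\in J_\beta/\pi_k$.

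Let $\mathfrak I$ be the module of sequences in the $I_k$ that converge uniformly on $\cO^\times$. Call a sequence $\sigma[e,\xi_k,x]$ \emph{elementary} if $e$ is a residue disc and $\xi_k\to\xi_0$ on the disc of radius $p^{-1/2}$ around $e$. Let $\mathfrak E$ be the $\cG$-module generated by $\mathfrak I$ and the elementary sequences. We claim that $\mathfrak I$ is the kernel of $\mathfrak E\to\prod_kJ_\beta/\pi_k$, and that the limit map $\mathfrak I\to\St$ extends to an equivariant map $\lim:\mathfrak E\to\St$ with
\begin{equation}\label{lim}
\lim\sigma[e,\xi_k,x]=-1_e\int_x^z\xi_0 .
\end{equation}

There are two relations, both consequences of \eqref{inter}. The first changes the base point in a residue disc:
\begin{equation}\label{R1}
\sigma[e,\xi,x]-\sigma[e,\xi,y]=b\,1_{\PP\setminus e}\int_x^y\xi .
\end{equation}
The second subdivides the ball $\Z_p$ into the residue discs $e_i=i+p\Z_p$:
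\begin{equation}\label{R2}
\beta\,\sigma[\Z_p,\xi,x]-\sum_{i=0}^{p-1}\sigma[e_i,\xi,i]
=b\sum_i1_{\PP\setminus e_i}\int_x^i\xi+(1-pb)\Bigl(1-\frac\beta\alpha\Bigr)1_{\Z_p}\int_x^z\xi .
\end{equation}
Using their translates, any element of $\mathfrak E$ can be rewritten with one term $\sigma[e,\xi_e,x_e]$ for each ball of a fixed small radius. The $\xi_e$ are then determined by the image in $J_\beta/\pi_k$. So the claim follows once we check that the right-hand sides lie in $\mathfrak I$ and that both relations respect \eqref{lim}.

For \eqref{R1} this is clear, because $(z\wedge w)^k\to1$ for $z\notin e$, and $1_{\PP\setminus e}=-1_e$ in $\St$. The same argument treats \eqref{R2} outside $\Z_p$. For $z\in e_{i_0}$, the integrals in \eqref{R2} have absolute value $O(k)$, so the right-hand side is $o(1)$ plus
\[
\sum_{i\neq i_0}\int_z^i(z-t)^k\xi(t)\,dt=\sum_{i\neq i_0}\ \sum_{r\geq0}\frac{\xi^{(r)}(z)}{r!}\,\frac{(i-z)^{k+r+1}}{k+r+1}.
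\]
Here $i-z$ is a unit and $|\xi^{(r)}(z)/r!|=O(p^{-r/2})$. Our choice of $k$ gives $|k+r+1|_p^{-1}\leq2p(r+1)$. Hence the sum converges uniformly to its value at $k=0$. Modulo constants, the right-hand side of \eqref{R2} thus tends to
\[
-p\,1_{\Z_p}\int_x^z\xi_0+\sum_i1_{e_i}\int_i^z\xi_0 .
\]
On the left, $\beta\,\sigma[\Z_p,\xi,x]=a_p(k)^{-1}g^{-1}\sigma[p\Z_p,\xi(t/p),px]$ with $g=\mathrm{diag}(p,1)$. Rule \eqref{lim} assigns to this the limit $-p\,1_{\Z_p}\int_x^z\xi_0$. The two sides agree, and the claim is proved.

\emph{Step 2: the limit of $w_k$.} Put $u=w\bar z/(\bar wz)$. For a suitable multiple $\xi$ of $\Nm(w)^{-j-1}$, varying analytically with $k$, we have
\[
(z\wedge w)^k\xi(w)\,w\wedge dw=\Nm(z)^j\,(2-u-u^{-1})^j\,\frac{du}u .
\]
Let $A(u)$ be the primitive of $(2-u-u^{-1})^jdu/u$ with $A(u^{-1})=-A(u)$. It is $\binom kj\log_pu$ plus a Laurent polynomial. Let $x_e$ be a root of unity in the residue disc $e$, and let $u_e$ be the value of $u$ at $w=x_e$. Then $P_e=\binom kj\Nm^j\cL+\Nm^jA(u_e)$ is a polynomial in $z$ and $\bar z$. On $e$ we have $\binom kj\Nm^j\cL=\int_{x_e}^z\xi+P_e$. Now \eqref{inter} gives
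\[
w_k=\sum_e\sigma[e,\xi,x_e]+b\,\Nm(z)^j\sum_{\zeta^{p+1}=1,\ \zeta\neq1}A(\zeta u_0),
\]
where $u_0$ is the principal unit part of $\bar z/z$. The sum of the $A(\zeta)$ is zero by symmetry. As $2-\zeta-\zeta^{-1}\in\Z_p^\times$, each $A(\zeta u_0)-A(\zeta)$ tends to $\log_pu_0=-\cL(z)$. The elementary terms contribute $-\cL$ by \eqref{lim}. Hence $w=(w_k)$ lies in $\mathfrak E$, and $\lim w=-(p+1)\cL$.

\emph{Step 3: homology.} The image of $C(w)$ in $H_1(\mathfrak E/\mathfrak I)$ comes from $H_1$ of the analytic family $\cA_{-k-2}/(U_p-a_p(k)^{-1})$ over $\Lambda$. That is a finite $\Lambda$-module. Its localisation at $f$ is zero, by Lemma \ref{nocomp} for $k=0$ and Nakayama's lemma. So there is a good Hecke operator $T$ with coefficients in $\Lambda$, non-zero on $f$, such that $T\,C(w)$ comes from $H_1(\mathfrak I)$. A class in $H_1(\mathfrak I)$ defines a convergent sequence in the $\bH_k$. Applying $\lim$ shows that $T\,C(w_k)$ tends to $-(p+1)\,T\,C(\cL)$ in $H_1(\St)_f=\bH_0$. Finally, $C(\cL)=\bP-\bar\bP$.
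\end{proof}

\subsection{A $p$-adic period}

Let $f_\alpha,f_\beta$ be the stabilisations of $f_k$, with $\bU$-eigenvalues $\alpha,\beta$. For $\phi$ in their span, let $d^{-k-1}\phi$ be Coleman's Eichler integral. For overconvergent $G$ of weight $k+2$ put
\[
\langle\phi,G\rangle=\res(d^{-k-1}\phi\cdot G),\qquad \Pi_k=\langle f_\alpha,f_\beta\rangle .
\]
By \cite{Co1} and \cite{Co2}, this is $\pm1/k!$ times the Poincar\'e pairing. It depends only on the components of $G$ in the generalised eigenspaces of $f_\alpha$ and $f_\beta$. These are lines, because the Galois representation of $f_k$ is non-split at $p$.

\begin{proposition}\label{period}
We have $k\,\Pi_k\to\pm(1-p^{-1})\deg(\pi_E)\ord_p(q_E)\,\Omega^2$.
\end{proposition}

\begin{proof}
Locally at $p$, the Galois representation of the Hida family is an extension of two characters. Ohta's Eichler--Shimura isomorphism \cite[Proposition 10.1.1]{KLZ} gives $\Lambda$-adic bases of their Dieudonn\'e modules. Up to factors that tend to $\pm1$, these specialise to the differential $\omega_{f_k}$ and to the unit root class $\eta_{f_k}$ dual to it. The duality is taken in level $M$ for $k>0$ and in level $pM$ for $k=0$. In these bases the extension is a class $c$ for the character $\chi_{\rm cyc}^{k+1}\mathrm{ur}(a_p(k)^{-2})$.

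Coleman's map \cite[\S8.2]{KLZ} specialises for $k>0$ to
\[
\Col(c)(k)=\pm\frac1{k!}\,\frac{1-\alpha/\beta}{1-\beta/(p\alpha)}\,\log(c_k).
\]
The Bloch--Kato logarithm $\log(c_k)$ is, up to sign, the coefficient of $\eta_{f_k}$ in the Frobenius eigendecomposition of $\omega_{f_k}$. That decomposition is $f_k=(\alpha f_\alpha-\beta f_\beta)/(\alpha-\beta)$. So $\log(c_k)$ is $\pm k!\,\Pi_k\,\alpha\beta/(\alpha-\beta)^2$, up to the factors above, and $\Col(c)(k)/\Pi_k\to\pm1$. At $k=0$ the class $c_0$ lies in $H^1(\Q_p,\Q_p(1))$. Its valuation is the monodromy pairing of $\omega_f$ with itself, which is $\pm\deg(\pi_E)\ord_p(q_E)\Omega^2$.

It remains to show that $k\Col(c)(k)\to\pm(1-p^{-1})\ord_p(c_0)$. Consider the characters $\chi_{\rm cyc}^{k+1}\mathrm{ur}(1+y)$ for $(k,y)$ near $(0,0)$. Their cohomology is computed by a complex of free modules of ranks $2$ and $1$, in degrees $1$ and $2$, whose $H^2$ is the residue field at the origin. Hence $H^1$ is generated by an element $z=ke_1+ye_2$, and $\Col(z)$ is analytic. At the origin $e_1$ deforms in the cyclotomic direction, so it is a multiple of the Kummer class of $p$. The class $e_2$ deforms in the unramified direction, so it has valuation zero.

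Along any curve $y=y(k)$ through the origin, $H^1$ is generated by $z/k$. Thus $k\Col(c)$ tends to $\ord_p(c_0)\cdot\Col(z)(0,0)/\ord_p(e_1)$, and the last ratio does not depend on the curve. On the curve $y=0$ we may compute it with the system $(1-\zeta_{p^m})_m$. This has valuation one, and its image is the Kubota--Leopoldt zeta function, whose residue is $1-p^{-1}$.
\end{proof}

\section{Proof of the main theorem}\label{S4}

Let $\cS$ be the space of Schwartz functions on $B_\A\times\A^\times$. It carries the extended Weil representation of $\GL_2(\A)\times B_\A^\times\times B_\A^\times$ (see \cite[\S2.1]{YZZ}). Fix $\Phi\in\cS$ invariant under the ad\`elic group $U_0(M)\subset\GL_2(\A)$, and choose $\cU$ so that $\cU\times\cU$ fixes $\Phi$. The function $T_\Phi(x)=\Phi(x,\nr(x)^{-1})$ on $B^\times_\A$ is a Hecke operator. For $Z_1,Z_2\in\bH_0$ let $(Z_1\cdot Z_2)_\Phi$ be the intersection number of $Z_1$ and $T_\Phi Z_2$.

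Decompose $B=\cV_1\oplus\cV_2$ with $\cV_1=K$ and $\cV_2=K^\perp$. For each positive rational $p$-unit $\nu$, give $B$ the form $\nu\nr$, and write $\Phi(\cdot,\nu)$ as a sum of products $\varphi_1\otimes\varphi_2$. Only finitely many $\nu$ contribute. Below, an unlabelled sum runs over $\nu$ and these products, with $s=s_{\varphi_1}$, $\tilde g=\tilde g_{\varphi_1}$ and $h=h_{\varphi_2}$. We use one large even $n$ in \eqref{gtilde}, and call the two segments $\Delta_1$ and $\Delta_2$. By averaging, we may take $\hat R$ and $s$ to depend $\SL_2(\Z/N\Z)$-equivariantly on $\varphi_1$. Define
\[
\cI(\Phi)=\sum\gamma_{\varphi_1}\bigl(d^{-1}f^{[p]}\cdot h\bigr),\qquad \cI_k=\sum\gamma_{\varphi_1}\bigl(d^{-1-j}f_k^{[p]}\cdot h\bigr).
\]
Then $\cI_k\to\cI(\Phi)$.

We first attach an overconvergent form to these data. Introduce the Rankin--Cohen bracket and the corresponding harmonic polynomial on $B$:
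\[
[A,h]=\sum_{i=0}^j\binom ji^2d^iA\cdot(-d)^{j-i}h,\qquad Y(x_1+x_2)=\sum_{i=0}^j\binom ji^2\nr(x_1)^i(-\nr(x_2))^{j-i}.
\]
The symmetric space of $B$ is a product of two upper half planes. Let $\Gamma$ be the group of norm one elements of $B$ in $\cU\cdot\GL_2(\Z_p)$. The harmonic polynomials of degree $k$ form the representation $\mathrm{Sym}^k\otimes\mathrm{Sym}^k$ of $\Gamma\times\Gamma$. Its $H_1$ vanishes, by the K\"unneth formula and the vanishing of $H_0(\Gamma,\mathrm{Sym}^k)$. So there is a $2$-chain $\mathcal B$ with harmonic coefficients such that, modulo $\Gamma\times\Gamma$,
\begin{equation}\label{bdry}
\partial\mathcal B=\tfrac1n\,(\{c_0\}\times\Delta_2)\otimes Y .
\end{equation}
Put $\vartheta=\sum_\nu\nu^j\vartheta_{\mathcal B}$. By \S\ref{KM}(c) and the heat equation, $\sum[\hat R,h]-\vartheta$ is weakly holomorphic. Hence
\[
G=\sum[s,h]-\vartheta\quad\text{on }W,\qquad G'=\sum[s',h]-\vartheta\quad\text{on }W'
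\]
are overconvergent forms of weight $k+2$ and tame level $\Gamma_0(M)$. Set $\Theta=\bU G-p^{-1}G'$. Since $s=\tilde g-p^{-1}\bV s'$ and $\varpi'_*h=0$, its $q$-expansion is
\begin{equation}\label{Theta}
\Theta=\bU\Bigl(\sum[\tilde g,h]-\vartheta(q)+p^k\vartheta(q^{p^2})\Bigr).
\end{equation}
For $\rho\in\{\alpha,\beta\}$, let $y_\rho$ be the scalar for which $\Theta-y_\rho(\bU-p^{-1}\bV)f_k$ has no $f_\rho$-component. Each $y_\rho$ depends on the choice of $\mathcal B$, but their difference does not.

\begin{proposition}\label{recip}
We have $\displaystyle \cI_k=\frac{a^2-(p+1)^2}{(\alpha-\beta)^2}\,(y_\alpha-y_\beta)\,\Pi_k$.
\end{proposition}

\begin{proof}
Let $F=d^{-k-1}f_k$ and $\mathfrak d=G'-G=\sum[s'-s,h]$. The adjoint of the differential operator $[\,\cdot\,,h]$ sends $F^{[p]}$ to an overconvergent form of weight one. Modulo the image of $d$, which $e_{\ord}$ kills, that form is $d^jF^{[p]}\cdot h$. So Proposition \ref{mock}(ii) gives $\cI_k=\res(F^{[p]}\mathfrak d)$.

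The function $F$ is analytic on the supersingular discs, and $pF^{[p]}=pF-a\bV F+\bV^2F$. On the annuli let $F_1=\varpi^*F$ and $F_2=\varpi'^*F$. These are $(F,\bV F)$ as seen from $W$, and $(\bV F,F)$ as seen from $W'$. Since $s'-s$ is a pull-back from $X'$ and $\varpi'_*h=0$, we have $\bU\mathfrak d=-\mathfrak d$. By adjointness and the change of orientation, $\res(\bV^2F\cdot\mathfrak d)=\res(F_1\mathfrak d)$. Thus
\[
p\,\cI_k=(p+1)\res(F_1\mathfrak d)-a\res(F_2\mathfrak d)
=-(p+1)\langle f_k,\bU G'+G\rangle+a\langle f_k,G'+\bU G\rangle .
\]

Next, $\bU G'=pG-\sum[\mathfrak e,h]$, where $\mathfrak e=(\bU^2+p)s\in S_K$. The part of $\mathfrak e$ that comes from $X$ contributes a cusp form of level $M$. The part from $X'$ contributes a form killed by both traces, which is new at $p$. Both pair to zero with $f_k$. Hence $\langle f_k,\bU G'\rangle=p\langle f_k,G\rangle$. The functional $\langle f_k,\cdot\rangle$ is also killed by $\bU^2-a\bU+p$. These two facts give
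\[
p\,\cI_k=\bigl\langle f_k,((p+1)\bU-pa)\,\Theta\bigr\rangle .
\]
Let $f^{(\rho)}$ be the $f_\rho$-component of $f_k$. The $f_\rho$-component of $\Theta$ is $y_\rho(\rho-\rho^{-1})f^{(\rho)}$. The proposition now follows from
\[
((p+1)\rho-pa)(\rho-\rho^{-1})=a^2-(p+1)^2,\qquad \langle f_k,f^{(\alpha)}\rangle=-\langle f_k,f^{(\beta)}\rangle=\frac{p\,\Pi_k}{(\alpha-\beta)^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{coef}
We have
\[
\frac{y_\alpha-y_\beta}k\longrightarrow\pm\frac{2^r(p+1)}{\log_p\epsilon}\Bigl((\bP\cdot\bar\bP)_\Phi-(\bar\bP\cdot\bP)_\Phi\Bigr),
\]
where the integer $r$ depends only on conventions.
\end{proposition}

\begin{proof}
\emph{Step 1: $\Theta$ is the generating series of a cycle.} Let $\mathcal M\subset\mathrm{End}(\cO)$ be the set of matrices of rank one modulo $p$. Since $p$ is inert, $x=x_1+x_2$ lies in $\mathcal M$ exactly when $x_1$ and $x_2$ are units and $p\mid\nr(x)$. Consider the functions on $\mathcal M$ that are homogeneous of degree $k$ and analytic on each residue class. Let $\cC_k$ be the $\cG\times\cG$-module compactly induced from them. It contains $\cP_k\otimes\cP_k$, through the harmonic polynomials. Restriction to sub-balls in each factor defines commuting operators $\bU_1$ and $\bU_2$, and $\bU_1\bU_2$ is compact.

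The elements $(\epsilon^{n/2},\epsilon^{\mp n/2})$ of $\Gamma\times\Gamma$ multiply one of $x_1,x_2$ by $\epsilon^n$ and fix the other. Moreover $\cL(\epsilon^nx_1)=\cL(x_1)+2n\log_p\epsilon$. So by \eqref{bdry},
\[
\cZ=\frac{(\Delta_1\times\Delta_2)\otimes Y(x)\cL(x_1)}{2n^2\log_p\epsilon}-\mathcal B
\]
is a cycle, and defines a class in $H_2(\cC_k)$. For $m\geq1$ define a functional on $H_2(\cC_k)$ by
\[
\ba_m\bigl(\Delta\otimes[b_1,b_2]\otimes\phi\bigr)=\sum_{\substack{x\in B_+^\times\cap\mathcal M\\ \ord_p\nr(x)=m}}T_\Phi(b_1^{-1}xb_2)\,\frac{\phi(x)}{\nr(x)^j}\,(\Delta\cdot\D_x).
\]
It is an intersection number with the graph of a correspondence. By \eqref{Theta} and \S\ref{KM}(a),(b), we have $\ba_m(\cZ)=a_1(\bU^{m-1}\Theta)$. The index $m$ is a distance in the tree, and removing the first or the last edge of a path gives $\ba_{m+1}=\ba_m\bU_1=\ba_m\bU_2$. Likewise, applying a good $T_\ell$ to either factor of $\cZ$ corresponds to applying $T_\ell$ to $\Theta$.

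On $H_1(\cP_k)_f^{\otimes2}=\bH_k^{\otimes2}$ we can also define $\ba_0$, by summing over the $x$ that are invertible at $p$. By the Hecke relations, a class $\cZ'$ in this space corresponds in the same way to the form $\ba_0(\cZ')(\bU-p^{-1}\bV)f_k$.

\emph{Step 2: the eigencomponents.} Filter $\cC_k$ by the powers of $\nr$. Restricting to the matrices $x=z_1\otimes z_2$ of rank one identifies the $i$-th graded piece with $\cA_{k-2i}\hat\otimes\cA_{k-2i}$. On the $i$-th step of the filtration the slopes tend to infinity with $i$. Fix $\rho$, and pass to the generalised eigenspace for $(f_k,\rho)$ in both factors. By Lemma \ref{nocomp} and the K\"unneth formula, both maps
\[
H_2(\cP_k\otimes\cP_k)_f\longrightarrow H_2(\cC_k)\longrightarrow H_2(\cA_k\hat\otimes\cA_k)
\]
then become isomorphisms. Let $\cZ^\rho\in\bH_k^{\otimes2}$ correspond to $\cZ$.

We claim that $y_\rho=\ba_0(\cZ^\rho)$. Choose a polynomial $T$ in the $\bU_i$ and the good Hecke operators of both factors, non-zero on our eigensystem. We require it to kill every other generalised eigenspace on which $\bU_1\bU_2$ has slope at most that of $\rho^2$. We ask this both in $H_2(\cC_k)$ and in the overconvergent forms, where the two factors act in the same way. Then
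\[
\lim_m\rho^{-2m}a_1(\bU^{2m}T\Theta)=\lim_m\rho^{-2m}\ba_1\bigl((\bU_1\bU_2)^mT\cZ\bigr).
\]
The left side is a fixed non-zero multiple of $y_\rho$. The right side is unchanged when $\cZ$ is replaced by $\cZ^\rho$. The claim follows from the end of Step 1.

Modulo $\cP_k\otimes\cP_k$, the coefficient $Y\cL(x_1)$ is invariant under the torus. So $\cZ$ becomes the product of the closed geodesic with itself, with coefficient $\pm Y\cL(x_1)/(4\log_p\epsilon)$. On $x=z_1\otimes z_2$ we have $x_1=z_1\bar z_2/\sqrt D$, whence
\[
Y\cL(x_1)=\binom kj(-D)^{-j}\,\Nm(z_1)^j\Nm(z_2)^j\bigl(\cL(z_1)-\cL(z_2)\bigr).
\]
Let $Z^0=C(\Nm^j)\in H_1(\cP_k)$. Since $H_0(\cP_k)=0$, the class $C(\Nm^j\cL)\in H_1(\cA_k/\cP_k)$ has a lift $Z^1\in H_1(\cA_k)$. Thus, up to a classical class, $\cZ$ restricts to a multiple of $Z^1\otimes Z^0-Z^0\otimes Z^1$. Classical classes contribute equally to $\cZ^\alpha$ and $\cZ^\beta$. By the definition of $w_k$, the two refinements of $\binom kjZ^1$ differ by $C(w_k)$. Therefore
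\begin{equation}\label{diff}
y_\alpha-y_\beta=\pm\frac{(-D)^{-j}}{4\log_p\epsilon}\;\ba_0\bigl(C(w_k)\otimes Z^0-Z^0\otimes C(w_k)\bigr).
\end{equation}

\emph{Step 3: the limit.} On $\bH_k^{\otimes2}$, Step 1 gives
\[
\frac{\alpha-\alpha^{-1}}{\alpha-\beta}\,\ba_0=\lim_m\alpha^{-m}\ba_m,
\]
and the right side depends only on the ordinary part of a class. Represent a basis of $\bH$ by $\Lambda$-adic ordinary eigencycles. Every $x$ occurring in $\ba_m$ is congruent modulo $p^m$ to a matrix $z_1\otimes z_2$. Evaluating the coefficients there computes the limit with an error $O(p^m)$, uniformly in $k$, by a finite sum that is continuous in $k$. So the pairings $\ba_0$ converge.

At $k=0$ we may take coefficients that are constant on residue discs, and then $m=1$ already gives the exact value. It is the intersection number on the curve of Iwahori level, twisted by $T_\Phi$ and by the Atkin--Lehner involution at $p$. That involution is a sign on $\bH_0$. Hence $\ba_0$ tends to $(\ \cdot\ )_\Phi$, up to sign and a factor $2$ from $\pm x$. Now insert Lemma \ref{plus} and Proposition \ref{minus} in \eqref{diff}, noting that $Z^0=C(\omega\circ\Nm)$ in $\bH_k$.
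\end{proof}

The Euler factor in Proposition \ref{recip} tends to $1$. Multiplying the limits in Propositions \ref{period} and \ref{coef} therefore proves the following.

\begin{theorem}\label{exact}
For every $\Phi\in\cS$ fixed by $U_0(M)$,
\[
\cI(\Phi)=c_E\cdot\frac{\Omega^2\bigl((\bP\cdot\bar\bP)_\Phi-(\bar\bP\cdot\bP)_\Phi\bigr)}{\log_p\epsilon}.
\]
Up to sign and a power of $2$, the constant $c_E\in\Q^\times$ equals $(p-p^{-1})\deg(\pi_E)\ord_p(q_E)$.
\end{theorem}

To obtain Theorem \ref{main} we separate the characters, by a seesaw argument like that of \cite{Pr2}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cI_\psi(\Phi)$ be the average of $\psi_1^{-1}(t_1)\psi_2^{-1}(t_2)\,\cI((t_1,t_2)\Phi)$ over $t_1,t_2\in K_\A^\times/K_+^\times\A^\times$. By Theorem \ref{exact} and \eqref{defP},
\begin{equation}\label{avg}
\cI_\psi(\Phi)=\pm c_E\,(\ell_{\psi_1}\cdot\ell_{\psi_2})_\Phi\,\frac{\Reg(P_{\psi_1},P_{\psi_2})}{\log_p\epsilon}.
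\end{equation}

We first identify the left side. Let $\cS_i$ be the Schwartz space of $\cV_{i,\A}\times\A^\times$. The $\psi_g$-coinvariants of $\cS_1$ and the $\psi_h$-coinvariants of $\cS_2$ are $\pi_g$ and $\pi_h$ (\cite[Theorem 4.6]{JL}). The quotient maps are given by summing $\eta_{\varphi_1}$, respectively $h_{\varphi_2}$, over $\nu$ and averaging against the character. They are non-zero and defined over $\bar\Q$, by \S\ref{oc}.

The pair $(t_1,t_2)$ acts on $\cV_1$ and $\cV_2$ by $a_1=t_1/t_2$ and $a_2=t_1/\bar t_2$. These are all the pairs with $\Nm a_1=\Nm a_2$, and $\psi_g(a_1)\psi_h(a_2)=\psi_1(t_1)\psi_2(t_2)$. Induce $\cS$ compactly from this group of pairs to $K^\times_\A\times K^\times_\A$. The result is the part of $\cS_1\otimes\cS_2$ supported where the two $\A^\times$-coordinates differ by a norm. Hence, prime by prime, the $(\psi_1,\psi_2)$-coinvariants of $\cS$ are a direct summand of $\pi_g\otimes\pi_h$. Integrating over $K_\A^\times\times K_\A^\times$ and using Hasse's norm theorem gives the seesaw identity: for algebraic $\Phi$, there is an algebraic vector $v_\Phi\in\pi_g\otimes\pi_h$ such that $\cI_\psi(\Phi)$ is the sum of the iterated integrals of $f\otimes v_\Phi$ for the two stabilisations. Up to a non-zero algebraic factor, $v_\Phi$ is the image of $\Phi$ at the primes of a large finite set, and is spherical elsewhere.

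These two integrals are equal. Indeed, multiplying both weight one forms by $\chi_K\circ\det$ exchanges the stabilisations, since $\chi_K(p)=-1$. It fixes $v_\Phi$, since the two $\A^\times$-coordinates differ by a norm.

Now consider the right side of \eqref{avg}. The functionals $\ell_{\psi_1}$ and $\ell_{\psi_2}$ have opposite signs at infinity, and the intersection pairing is perfect between opposite signs. The operator $T_\Phi$ on $\pi_B$ is the first Whittaker coefficient of the image of $\Phi$ under Shimizu's surjection $\cS\to\pi_f\otimes\pi_B\otimes\pi_B$ (see \cite[\S2.2]{YZZ}). Thus $(\ell_{\psi_1}\cdot\ell_{\psi_2})_\Phi$ is the value at $f\otimes\Phi$ of a non-zero algebraic invariant form on $\pi_f\otimes\cS$. Since $f$ generates $\pi_f$, this value is non-zero for some algebraic $\Phi$ fixed by $U_0(M)$.

At each prime that invariant form factors through the $(\psi_1,\psi_2)$-coinvariants, and so defines a local invariant trilinear form. By \cite{Pr1}, such a form is unique up to a scalar, and at unramified primes it is non-zero on spherical vectors. Hence the invariant trilinear forms on $\pi_f\otimes\pi_g\otimes\pi_h$ form a line, spanned by an algebraic $\lambda_0$, and $\lambda_0(f\otimes v_\Phi)\neq0$ for our $\Phi$. The iterated integral is therefore $c\lambda_0$ for some $c\in\bar\Q_p$. Evaluating at $f\otimes v_\Phi$ and using \eqref{avg} shows that $c$ is a non-zero algebraic multiple of $\Reg(P_{\psi_1},P_{\psi_2})/\log_p\epsilon$.
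\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both factors $L(E/K,\psi_i,s)$ vanish to odd order. If the total order exceeds two, one of the $P_{\psi_i}$ is zero, and Theorem \ref{main} applies.

Otherwise both points are non-zero. Choose $G_K$-eigenvectors $e_1\in\varrho_g$ and $f_1\in\varrho_h$ for $\psi_g$ and $\psi_h$, and let $e_2,f_2$ be their images under Frobenius at $p$. There are two independent equivariant maps, supported on $\Ind\psi_1$ and $\Ind\psi_2$, which send $e_1\otimes f_1$ to $P_{\psi_1}$ and $e_2\otimes f_1$ to $P_{\psi_2}$. The regulator of \cite{DLR} evaluates them on $v\otimes f_1$ and $v\otimes f_2$, where $v=\alpha_ge_1+e_2$ is a Frobenius eigenvector. The resulting points are $(\alpha_gP_{\psi_1},\bar P_{\psi_1})$ and $(P_{\psi_2},\alpha_g^{-1}\bar P_{\psi_2})$. Hence $R_{g_\alpha}(E,\varrho)=\Reg(P_{\psi_1},P_{\psi_2})$.

Finally, the adjoint of $\varrho_g$ is $\chi_K\oplus\Ind(\psi_g/\psi_g')$, and the second summand is totally odd. So the unit $u_{g_\alpha}$ is a non-zero multiple of $\epsilon$, and \eqref{ES} follows from Theorem \ref{main} on rescaling the test vectors.
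\end{proof}

\begin{thebibliography}{DHRV}

\bibitem[BeDi]{BeDi} J. Bella\"iche, M. Dimitrov, \emph{On the eigencurve at classical weight 1 points}, Duke Math. J. 165 (2016).

\bibitem[BD]{BD} M. Bertolini, H. Darmon, \emph{The rationality of Stark--Heegner points over genus fields of real quadratic fields}, Ann. of Math. 170 (2009).

\bibitem[BSV]{BSV} M. Bertolini, M. Seveso, R. Venerucci, \emph{Balanced diagonal classes and rational points on elliptic curves}, Ast\'erisque 434 (2022).

\bibitem[Br]{Br} R. Branchereau, \emph{The Kudla--Millson form via the Mathai--Quillen formalism}, Canad. J. Math. 76 (2024).

\bibitem[BE]{BE} C. Breuil, M. Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Q_p)$ et compatibilit\'e local-global}, Ast\'erisque 331 (2010).

\bibitem[CR]{CR} D. Casazza, V. Rotger, \emph{Stark points and Hida-Rankin $p$-adic $L$-function}, arXiv:1802.08450.

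\bibitem[CL]{CL} P. Charollois, Y. Li, \emph{Harmonic Maass forms associated to real quadratic fields}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Co1]{Co1} R. Coleman, \emph{A $p$-adic Shimura isomorphism and $p$-adic periods of modular forms}, Contemp. Math. 165 (1994).

\bibitem[Co2]{Co2} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).

\bibitem[Da]{Da} H. Darmon, \emph{Integration on $\mathcal H_p\times\mathcal H$ and arithmetic applications}, Ann. of Math. 154 (2001).

\bibitem[DHRV]{DHRV} H. Darmon, M. Harris, V. Rotger, A. Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).

\bibitem[DLR]{DLR} H. Darmon, A. Lauder, V. Rotger, \emph{Stark points and $p$-adic iterated integrals attached to modular forms of weight one}, Forum Math. Pi 3 (2015).

\bibitem[DR]{DR} H. Darmon, V. Rotger, \emph{Stark--Heegner points and diagonal classes}, Ast\'erisque 434 (2022).

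\bibitem[DV]{DV} H. Darmon, J. Vonk, \emph{Singular moduli for real quadratic fields: a rigid analytic approach}, Duke Math. J. 170 (2021).

\bibitem[FK]{FK} J. Funke, S. Kudla, \emph{On some incomplete theta integrals}, Compos. Math. 155 (2019).

\bibitem[Gr]{Gr} M. Greenberg, \emph{Stark--Heegner points and the cohomology of quaternionic Shimura varieties}, Duke Math. J. 147 (2009).

\bibitem[GS]{GS} R. Greenberg, G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).

\bibitem[GMM]{GMM} X. Guitart, M. Masdeu, S. Molina, \emph{An automorphic approach to Darmon points}, Indiana Univ. Math. J. 69 (2020).

\bibitem[Ha]{Ha} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. Reine Angew. Math. 730 (2017).

\bibitem[JL]{JL} H. Jacquet, R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114 (1970).

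\bibitem[KLZ]{KLZ} G. Kings, D. Loeffler, S. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).

\bibitem[KM]{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[LMH]{LMH} M. Longo, K. Martin, Y. Hu, \emph{Rationality of Darmon points over genus fields of non-maximal orders}, arXiv:1801.05779.

\bibitem[Mok]{Mok} C. P. Mok, \emph{On a theorem of Bertolini--Darmon about rationality of Stark--Heegner points over genus fields of real quadratic fields}, arXiv:1801.09285.

\bibitem[PR]{PR} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques d'une courbe elliptique et points rationnels}, Ann. Inst. Fourier 43 (1993).

\bibitem[Pr1]{Pr1} D. Prasad, \emph{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

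\bibitem[Pr2]{Pr2} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).

\bibitem[YZZ]{YZZ} X. Yuan, S. Zhang, W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184 (2013).

\bibitem[Zw]{Zw} S. Zwegers, \emph{Mock theta functions}, thesis, Utrecht (2002), arXiv:0807.4834.

\end{thebibliography}

\end{document}
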